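# Euler systems without big image hypotheses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every absolutely irreducible $p$-adic Galois representation with $d^-=1$, and every lattice in it, an Euler system gives the expected divisibility in the cyclotomic main conjecture, integrally and without error terms. No element with one-dimensional coinvariants is needed, and the residual representation may be reducible. We also treat Greenberg local conditions and general coefficient rings. We deduce Kato's integral divisibility for all newforms of weight at least two and all odd $p$, and new cases of the Bloch–Kato conjecture for Rankin–Selberg convolutions. We also remove the image hypotheses, apart from irreducibility, from a Selmer finiteness theorem for $\mathrm{GSp}_4$ over imaginary quadratic fields. The proof does not use Kolyvagin derivatives.

## 1. Introduction

Let $K$ be a number field and $p$ a prime, with $p$ odd or $K$ totally imaginary. Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbf Q_p$, with uniformizer $\varpi$. Let $T$ be a stable $\mathcal O$-lattice in a representation $V$ of $G_K$, unramified outside a finite set $S$ of finite places containing those above $p$. Write $G_S$ for the Galois group of the maximal extension $K_S$ unramified outside $S\cup\infty$. Put
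$$V^*=V^\vee(1),\qquad d^-=[K:\mathbf Q]\dim V-\sum_{v\mid\infty}\dim V^{G_v}.$$

### What was known

The theorems of Kato [Ka1], Perrin-Riou [PR], Rubin [Ru] and Mazur–Rubin [MR] turn an Euler system into a bound for a Selmer group. Besides irreducibility, they assume

**(τ)** some $\tau\in G_{K(\mu_{p^\infty})}$ has $\dim V/(\tau-1)V=1$.

For integral bounds they also assume that $T/\varpi T$ is irreducible and that $T/(\tau-1)T$ is free. Later refinements, such as [KLZ, §12], [BB] and [UK], keep hypotheses of this kind. These are serious restrictions.

- Condition (τ) fails whenever $G_{K(\mu_{p^\infty})}$ acts through an even special orthogonal group. For this reason the Bloch–Kato theorems for $\mathrm{GL}_2\times\mathrm{GL}_2$ [KLZ] and $\mathrm{GSp}_4\times\mathrm{GL}_2$ [LZ] require a nontrivial product of central characters. Studnia [St] found further failures and asked whether the Selmer group is still finite in those cases.
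- Kato's integral divisibility [Ka2, Theorem 12.5(4)] assumes that the image contains $\mathrm{SL}_2(\mathbf Z_p)$.
- Groutides's bound for $\mathrm{GSp}_4$ over an imaginary quadratic field [Gr] assumes residual irreducibility and the integral form of (τ).

Special cases have been treated by other means. Wuthrich [Wu] handles elliptic curves at odd semistable Eisenstein primes. Burungale and Tian [BT], following manuscripts of OpenAI that we know only through their account, control denominators in quadratic twist families at $p=2$. Both papers use the vanishing of a $\mu$-invariant. The paper [Th] proves finiteness without (τ) for particular representations with quaternionic image, using a Kolyvagin derivative at one prime.

### What is new

Let $\Gamma$ be the Galois group of the cyclotomic $\mathbf Z_p$-extension. Put $\Lambda=\mathcal O[[\Gamma]]$ and $\mathbf T=T\otimes\Lambda$, with $g$ acting as $g\otimes[g]^{-1}$. Kato's Iwasawa cohomology groups are
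$$\mathbf H^1=H^1(G_S,\mathbf T),\qquad \mathbf H^2=\ker\Big(H^2(G_S,\mathbf T)\to\bigoplus_{v\in S,\ v\nmid p}H^2(G_v,\mathbf T)\Big).$$
The module $\mathbf H^2$ contains the Pontryagin dual of the strict Selmer group.

**Theorem A.** *Suppose that $V$ is absolutely irreducible and $d^-=1$. Let $c$ be an Euler system for $T$ in the sense of [Ru, Definition 2.1.1], extending over the cyclotomic $\mathbf Z_p$-extension. If its class $c_\infty\in\mathbf H^1$ is not $\Lambda$-torsion, then $\mathbf H^1$ has rank one, $\mathbf H^2$ is torsion, and*
$$\operatorname{char}_\Lambda(\mathbf H^2)\ \text{ divides }\ \operatorname{char}_\Lambda(\mathbf H^1/\Lambda c_\infty)\quad\text{in }\Lambda .$$

We deduce this from Theorem 2.1, which allows Greenberg conditions and any complete Noetherian local coefficient ring with finite residue field.

The next theorem needs neither a $\mathbf Z_p$-extension nor a condition on $d^-$. The field $\Omega$, defined in §2, is a finite extension of $K(\mu_{p^\infty},(\mathcal O_K^\times)^{1/p^\infty})$. An element like $\gamma$ is also used in the classical theory without a $\mathbf Z_p$-extension [Ru, §9.1].

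**Theorem B.** *Suppose that $V$ is absolutely irreducible and that some $\gamma\in G_\Omega$ fixes no nonzero vector of $V$. Let $c$ be an Euler system for $T$ with any local conditions as in §2. If its bottom class is nonzero in $H^1(K,V)$, then the dual Selmer group in $H^1(G_S,V^*)$ is zero.*

Section 7 gives three applications.

- One inequality of Kato's main conjecture holds integrally for every newform of weight at least two and every odd $p$.
- For ordinary Rankin–Selberg convolutions, irreducibility replaces the big image hypothesis in the rank zero Bloch–Kato theorem. This covers trivial characters and answers Studnia's question.
- Groutides's finiteness theorem holds with his image hypotheses replaced by irreducibility in characteristic zero.

We do not prove opposite divisibilities, or the non-vanishing of Groutides's class.

### Method

We use auxiliary primes $q$ at which the Euler factor does *not* vanish. Twisting by characters of conductor $q$ and order $p^n$, with $n\to\infty$, deforms the Selmer complex over a power series ring.

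The first-order term of this deformation is a tame height pairing. We express it through the Frobenius of $q$ in a Heisenberg extension, and show that these pairings span all bilinear forms. Thus the differential of the deformed complex is a generic matrix, whose kernel is generated by its vector of minors. The Euler system lies in that kernel.

This argument fails on a bad locus. After preliminary twists, the remaining bad locus has codimension two, so it cannot support a pole.

Several ingredients come from elsewhere. Ultrafilter patching is due to Scholze, and was applied to Euler systems by Sweeting and by Loeffler–Zerbes. Tame characters serve as Iwasawa variables in work of Kriz–Nordentoft. Tame heights go back to Mazur–Tate, and the description of heights by Bockstein maps is in [Ne]. Our formula for them is a reciprocity law of Rédei type. Gras proposed using non-split auxiliary primes for the real abelian main conjecture. The determinantal formulation follows Kato and Burns–Sano [BS].

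## 2. Selmer complexes and the main theorem

A *coefficient ring* is a complete Noetherian local ring with finite residue field of characteristic $p$. We write $C(G,-)$ for continuous cochains and $\mathrm{Fr}$ for arithmetic Frobenius. "Amplitude" means Tor-amplitude.

### Selmer data

A *Selmer datum* over a coefficient ring $R$ is a free $R$-module $T$ of rank $d\ge1$ with a continuous $G_S$-action, together with a $G_v$-stable direct summand $T_v^+$ and a complex $U_v$ for each $v\in S$. There are two types of condition.

- **(G)** $U_v=C(G_v,T_v^+)$. This condition is *relaxed* if $T_v^+=T$.
- **(U)** $v\nmid p$, inertia acts trivially on $T_v^+$, and $U_v=C(G_v/I_v,T_v^+)$.

For finite $\Sigma\supseteq S$ put
$$\tilde C_\Sigma(T)=\operatorname{Cone}\Big(C(G_\Sigma,T)\oplus\bigoplus_{v\in S}U_v\to\bigoplus_{v\in S}C(G_v,T)\Big)[-1],$$
and write $\tilde H^i$ for its cohomology. The *dual Selmer group* consists of the classes in $H^1(G_S,V^*)$ orthogonal to $H^1(U_v)$ for all $v\in S$.

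We use the following standard facts [Ne]. The complex $\tilde C_\Sigma(T)$ is perfect of amplitude $[0,3]$ and commutes with base change. Its Euler characteristic is $-r$, where
$$r=d^--\sum_{v\mid p}[K_v:\mathbf Q_p]\operatorname{rk}(T/T_v^+).$$
It has amplitude $[1,2]$ at a prime $\mathfrak p$ if some element of $G_K$ fixes no nonzero vector in $T\otimes\kappa(\mathfrak p)$ or in its Tate dual. For $q\notin\Sigma$, inflation fits in a triangle
$$\tilde C_\Sigma(T)\to\tilde C_{\Sigma\cup q}(T)\to\big[T(-1)\xrightarrow{1-\mathrm{Fr}_q}T(-1)\big],\tag{2.1}$$
with the last complex in degrees $1,2$.

### Euler systems

Fix a set $\mathcal P$ of primes outside $S$, of density one. Let $K(q)$ be the maximal $p$-extension in the ray class field modulo $q$. Let $\mathfrak n$ run over finite subsets of $\mathcal P$ whose members have distinct residue characteristics. Let $G_{\mathfrak n}$ be the Galois group over $K$ of the compositum of the $K(q)$, $q\in\mathfrak n$. Put $T_{\mathfrak n}=T\otimes R[G_{\mathfrak n}]$, with $g$ acting as $g\otimes[g]^{-1}$.

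An *Euler system* is a family $c_{\mathfrak n}\in H^1(\tilde C_{S\cup\mathfrak n}(T_{\mathfrak n}))$ such that $T_{\mathfrak n\cup q}\to T_{\mathfrak n}$ sends
$$c_{\mathfrak n\cup q}\longmapsto\det(1-\mathrm{Fr}_q\mid T_{\mathfrak n}(-1))\cdot\inf(c_{\mathfrak n}).$$
By Shapiro's lemma, this is the norm relation of [Ru] and [Ka2].

### The determinant map

Write $\Delta(C)=\det^{-1}C$. Over a local ring $B$, suppose that $C\simeq[B^{h+1}\xrightarrow{D}B^h]$ in degrees $1,2$. Sending the standard basis of $\Delta(C)$ to the vector of signed maximal minors of $D$ defines
$$\theta:\Delta(C)\to H^1(C).$$
With the usual signs, this map is independent of the model and commutes with base change; compare [BS]. It is an isomorphism if $H^2(C)=0$. Over a field it is zero otherwise.

A triangle $C\xrightarrow{\iota}C'\to[B^d\xrightarrow{F}B^d]$, with the last complex in degrees $1,2$, identifies $\Delta(C)$ with $\Delta(C')$. Taking minors of a block triangular matrix gives
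$$\theta_{C'}=\det(F)\cdot\iota\circ\theta_C.\tag{2.2}$$

### The main theorem

Let $\mathcal V_n\subset K^\times$ consist of the elements all of whose valuations are divisible by $p^n$. Put
$$\Omega_n=K(\mu_{p^n},\mathcal V_n^{1/p^n}),\qquad\Omega=\bigcup_n\Omega_n .$$
The extension $\Omega/K$ is unramified outside $p\infty$. By finiteness of the class group, $\Omega$ is finite over $K(\mu_{p^\infty},(\mathcal O_K^\times)^{1/p^\infty})$.

If $q$ splits completely in $\Omega_n$, then $(\mathcal O_K/q)^\times\otimes\mathbf Z/p^n\cong\mathbf Z/p^n$ injects into $\mathrm{Cl}_q\otimes\mathbf Z/p^n$, where $\mathrm{Cl}_q$ is the ray class group. The injection splits. So there is a surjection $\operatorname{Gal}(K(q)/K)\to\mathbf Z/p^n$ that is totally ramified at $q$.

**Theorem 2.1.** *Let $c$ be an Euler system for a Selmer datum over $R$ with $r=1$. Assume the following, where $W=T\otimes\kappa(\mathfrak p)$ and $\mathfrak p$ runs over the associated primes of $R$.*

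- **(H1)** *$W$ is absolutely irreducible.*
- **(H2)** *For $v$ of type (U), $W_v^+=W^{I_v}$. For $v$ of type (G), both $W/W_v^+$ and $(W_v^+)^*$ have zero $I_v$-invariants.*
- **(H3)** *For some $\gamma\in G_\Omega$, the element $\det(1-\gamma\mid T)$ is a nonzerodivisor.*

*If every $v\mid p$ is relaxed, put $a=1$. Otherwise let $a\in R$ be a nonzerodivisor such that $T\otimes\kappa(\mathfrak q)$ is absolutely irreducible for every prime $\mathfrak q\not\ni a$.*

*Then there is $\mathfrak z\in\Delta(\tilde C_S(T))[1/a]$ such that $\theta(\mathfrak z)=c_\emptyset$ after localizing at any prime of $R[1/a]$ where $\tilde C_S(T)$ has amplitude $[1,2]$.*

Numerical bounds follow from the next lemma, in which $\ell$ denotes length.

**Lemma 2.2.** *Let $C$ be perfect of amplitude $[0,3]$ over a discrete valuation ring, with generic amplitude $[1,2]$ and Euler characteristic $-1$. Suppose that a non-torsion $c\in H^1(C)$ generically equals $\theta(\mathfrak z)$, with $\mathfrak z\in\Delta(C)$. Then $H^1$ has rank one, $H^2$ is torsion, and*
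$$\ell(H^2)\le\ell(H^1/c)+\ell(H^3).$$

*Proof.* Since $\theta\neq0$, the module $H^2$ is torsion. The module $H^0$ is both torsion and torsion-free, so it is zero. The complex is the direct sum of its shifted cohomology modules. Hence $\theta(\Delta(C))=\pi^m(H^1/H^1_{\rm tors})$, where $\pi$ is a uniformizer and $m=\ell(H^2)-\ell(H^1_{\rm tors})-\ell(H^3)$. ∎

## 3. Twisting by tame characters

We may add places of type (U) with $T_v^+=T$ to $S$, and remove them from $\mathcal P$. This changes neither the Selmer complexes nor the hypotheses. So assume that $\operatorname{Pic}\mathcal O_{K,S}=0$.

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbf N$. Limits and "almost all $n$" refer to $\mathcal U$.

An *ultraprime* $q$ is a sequence of primes $q_n\in\mathcal P$ of norm $\equiv1\bmod p^n$, together with decomposition groups, Frobenius elements, and surjections
$$\chi_{q,n}:\operatorname{Gal}(K(q_n)/K)\to\mathbf Z/p^n$$
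totally ramified at $q_n$. In a finite set $Q$ of ultraprimes, we always require distinct residue characteristics for each $n$. Put $Q_n=\{q_n:q\in Q\}$, $\Sigma=S\cup Q$ and $\Sigma_n=S\cup Q_n$.

Let $\mathcal G=G_K^{\mathbf N}$. An element $\sigma\in\mathcal G$ has a limit $\lim\sigma\in G_K$. Put $\chi_q(\sigma)=\lim\chi_{q,n}(\sigma_n)\in\mathbf Z_p$.

Let $T$ be a Selmer datum over a coefficient ring $A$, and let $u\in(1+\mathfrak m_A)^Q$. Write $M=T\langle u\rangle$ for $T$ with $\sigma$ acting as $\prod_q u_q^{\chi_q(\sigma)}\cdot\lim\sigma$. For an open ideal $J$ and large $n$, let $M_{J,n}$ be the twist of $T/JT$ by $\prod_q u_q^{\chi_{q,n}}$. It is a $G_{\Sigma_n}$-module.

Let $F$ denote any of the following complexes:

- the global cochains $C$ or the Selmer complex $\tilde C$;
- the local cochains $C_v$, unramified local cochains, or $U_v$, where $U_v=C_v$ for $v\in Q$;
- the compactly supported cochains $C_c=\operatorname{Cone}(C\to\bigoplus_{v\in\Sigma}C_v)[-1]$.

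Define
$$F_Q(M)=\varprojlim_J\ \prod_{\mathcal U}F(M_{J,n}).$$
Restriction, inflation, cones and cup products pass to these complexes. By a diagonal argument, a cochain is represented by one sequence of locally constant $M$-valued functions. In particular, a global 1-cochain can be evaluated on $\mathcal G$ and is determined by its values.

The universal twist is $T_Q=(T\otimes R_Q)\langle u\rangle$, where $R_Q=R[[s_q:q\in Q]]$ and $u_q=1+s_q$.

**Lemma 3.1.**

1. *$F_Q(M)$ is perfect and commutes with local base change of coefficient rings. For $Q=\emptyset$ it computes the usual cohomology.*
2. *If $q\notin Q$ and $u_q=1$, the cone of inflation $\tilde C_Q(M)\to\tilde C_{Q\cup q}(M)$ is $[M\xrightarrow{1-\mathrm{Fr}_q}M]$ in degrees $1,2$. The same holds for $C$.*
3. *An Euler system gives classes $c_Q\in H^1(\tilde C_Q(T_Q))$ with*
$$c_{Q\cup q}|_{s_q=0}=\det(1-\mathrm{Fr}_q\mid T_Q)\cdot\inf(c_Q).$$

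*Proof.* Modulo $\mathfrak m_A$ the twist is trivial. By (2.1) and local duality, the cohomology of $F(M_{\mathfrak m_A,n})$ has dimension bounded independently of $n$. So $F(M_{J,n})$ is homotopy equivalent to a minimal free complex of bounded size. There are only finitely many such complexes over $A/J$. One of them occurs for almost all $n$, and it represents the ultraproduct.

These models are compatible with reduction in $J$. They lift successively to a finite free $A$-complex, which represents $F_Q(M)$ because the transition maps are surjective. In particular,
$$H^i(F_Q(M))=\varprojlim_J\prod_{\mathcal U}H^i(F(M_{J,n})).$$
The base change map is a map of perfect complexes and is a quasi-isomorphism modulo the maximal ideal. This proves (1).

Statement (2) holds modulo every $J$ by (2.1). Minimal complexes that are isomorphic modulo every $J$ are isomorphic, by compactness.

For (3), push $c_{Q_n}$ forward by $[g]\mapsto\prod u_q^{-\chi_{q,n}(g)}\in R_Q/J$ and pass to the limit. ∎

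### Points

A *point* is a module $M=T\langle u\rangle$ over a coefficient ring $\mathfrak o$ that is a discrete valuation ring. Its fraction field $k$ may have characteristic $0$ or $p$. We write $W=M\otimes k$ and $F_Q(W)=F_Q(M)\otimes k$.

Points are plentiful. If $\mathfrak P$ is a non-maximal prime of a coefficient ring $A$ and $f\notin\mathfrak P$, some local homomorphism $A\to\mathfrak o$ kills $\mathfrak P$ but not $f$. Indeed, normalize a suitable one-dimensional quotient of $A/\mathfrak P$.

Local and global duality hold over the self-injective rings $\mathfrak o/J$. By Lemma 3.1(1), they pass to points.

- **(D1)** Local duality holds. The local Euler characteristic is zero for $v\nmid p$, including $v\in Q$.
- **(D2)** $H^3(k(1))=0$, and $0\to H^2(k(1))\xrightarrow{(\mathrm{inv}_v)}k^\Sigma\xrightarrow{\rm sum}k\to0$ is exact. This uses $\operatorname{Pic}\mathcal O_{K,S}=0$.
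- **(D3)** The pairing $H^i_c(W)\times H^{3-i}(W^*)\to k$ is perfect.

If some $u_w\ne1$, then $W$ and $W^*$ have no invariants, so $\tilde C_Q(W)$ has amplitude $[1,2]$. Put
$$X=\operatorname{im}\big(\tilde H^1(W)\to H^1(W)\big),\qquad Y=\operatorname{im}\big(H^2_c(W)\to\tilde H^2(W)\big).$$
The triangle $C_c\to\tilde C\to\bigoplus_{v\in\Sigma}U_v$ and (D3) identify $Y^\vee$ with the dual Selmer group. The same triangle gives the exact sequence
$$0\to Y\to\tilde H^2(W)\to\bigoplus_{v\in\Sigma}H^2(U_v)\to H^3_c(W).\tag{3.1}$$

Call the point *simple* if $\tilde H^1(W)\to X$ is bijective and $Y=\tilde H^2(W)$. For $v\in S$, fix a Frobenius lift and put
$$E_v=\det(1-\mathrm{Fr}_v\mid M)\det(1-\mathrm{Fr}_v\mid M^*).$$

**Lemma 3.2.** *A point is simple if both of the following hold.*

- *For each $v\in S$, either $T\otimes k$ satisfies (H2) at $v$, or $E_v\neq0$.*
- *For each $w\in Q$, either $u_w\ne1$, or $\det(1-\mathrm{Fr}_w\mid W)\ne0$.*

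*If $v\nmid p$ and $E_v\ne0$, then $U_v$ and $C_v$ are acyclic over $k$.*

*Proof.* It suffices that $H^0(\operatorname{Cone}(U_v\to C_v))=0=H^2(U_v)$ for all $v\in\Sigma$. For type (G), these groups are $H^0(G_v,W/W_v^+)$ and the dual of $H^0(G_v,(W_v^+)^*)$. For the full unramified condition, they vanish. The twist is unramified at $S$, so all the assertions follow from (D1). ∎

## 4. The twisted Selmer complex is generic

Fix $g_0\in G_K$ whose cyclotomic character is $1-e$ for a positive integer $e$. Let $w\in Q$. Call a new ultraprime $q$ *scalar for $(Q,w)$* if:

- $\chi_{q,n}$ vanishes on $G_v$ for every $v\in\Sigma_n$;
- $\lim\mathrm{Fr}_q$ is trivial in $G_S$;
- $\chi_w(\mathrm{Fr}_q)=e$, and $\chi_{w'}(\mathrm{Fr}_q)=0$ for the other $w'\in Q$.

Then $\mathrm{Fr}_q$ acts on every $T\langle u\rangle$ as the scalar $\alpha=u_w^e$.

At a point with $\alpha\ne1$, inflation identifies the cohomology for $Q$ and for $Q\cup q$. Taking $u_q=1+\epsilon$, with $\epsilon^2=0$, gives an extension of $W$ by itself. Its connecting map is the *Bockstein*
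$$\beta_q:\tilde H^1(W)\to\tilde H^2(W).$$

**Proposition 4.1.** *Suppose that $W$ is absolutely irreducible and $\alpha^2\ne1$. For scalar $q$, the maps $\beta_q$ factor through maps $X\to Y$, and these span $\operatorname{Hom}_k(X,Y)$. This remains true if $q$ must avoid the residue characteristics of finitely many given ultraprimes.*

*Proof.* **Step 1: factorization.** Write $\chi=\chi_q$. Use the differential
$$d(y,(y_v))=(dy,(y|_v-dy_v))$$
on $C_{c,Q}(W)$ and on
$$C'=\operatorname{Cone}\Big(C_{Q\cup q}(W)\to\bigoplus_{v\in\Sigma}C_v(W)\Big)[-1].$$
Inflation $C_{c,Q}(W)\to C'$ is a quasi-isomorphism by Lemma 3.1(2).

Take a Selmer cocycle with global component $x$, and lift it constantly to $W[\epsilon]$. Since $\chi$ vanishes locally at $\Sigma$, the differential of the lift has global component $\epsilon\,\chi\cup x$ and zero local components. So its Bockstein is the image of $(\chi\cup x,0)\in H^2(C')$. This depends only on the class of $x$, and its image lies in $Y$.

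**Step 2: a reciprocity law.** Let $\lambda\in Y^\vee$ correspond to a cocycle $b$ for $W^*$. As $b$ is in the dual Selmer group, all local invariants of $x\cup b$ vanish. By (D2), there is $\phi\in C^1_Q(k(1))$ with
$$d\phi=x\cup b .$$
For $\sigma\in\mathcal G$ put
$$\Phi(\sigma)=\phi(\sigma)-(\alpha-1)^{-1}\langle x(\sigma),b(\sigma)\rangle .$$
We claim that
$$\lambda(\beta_qx)=\rho_q\big(\Phi(\mathrm{Fr}_q)\big),\tag{4.1}$$
where $\rho_q:k(1)\to k$ is an isomorphism depending only on $q$.

By Step 1, there are a cocycle $(y,(y_v))$ of $C_{c,Q}(W)$ and a cochain $f\in C^1_{Q\cup q}(W)$ with
$$\chi\cup x=y+df,\qquad y_v=-f|_v .$$
By (D2), write $y\cup b=dz$ with $z\in C_Q^2(k(1))$. The definition of the pairing (D3) gives
$$\lambda(\beta_qx)=\sum_{v\in\Sigma}\mathrm{inv}_v(y_v\cup b-z).$$
The cochain
$$\eta=z+\chi\cup\phi+f\cup b\in C^2_{Q\cup q}(k(1))$$
is a cocycle. Its restriction at $v\in\Sigma$ is $z-y_v\cup b$. Its invariants sum to zero, so $\lambda(\beta_qx)=\mathrm{inv}_q\eta$.

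At $q$, the cochains $x,b,\phi,y,z$ are unramified. Both the full and the unramified local complexes of $W$ are acyclic, because $\alpha\neq1$. So locally $x=d\xi$, with $\xi=(\alpha-1)^{-1}x(\mathrm{Fr}_q)$, and $y=dy'$ with $y'$ unramified. The cochain $f+y'+\chi\cup\xi$ is a local cocycle, hence a coboundary. Thus $\eta$ is locally cohomologous to
$$(z-y'\cup b)+\chi\cup(\phi-\xi\cup b).$$
The first term is an unramified 2-cocycle, so its class is zero. The cochain $\phi-\xi\cup b$ is an unramified 1-cocycle with value $\Phi(\mathrm{Fr}_q)$ at Frobenius. Cup product with the totally ramified character $\chi$ maps unramified $H^1$ with coefficients in $k(1)$ isomorphically onto local $H^2$. This proves (4.1).

**Step 3: available Frobenius elements.** Let
$$L_n=K\big(\mu_{p^n},(\mathcal O_{K,\Sigma_n}^\times)^{1/p^n}\big).$$
Choose $j_n\in I_{w_n}$ with $\chi_{w,n}(j_n)=1$, and put $t=g_0jg_0^{-1}j^{e-1}\in\mathcal G$. Conjugation by $g_0$ acts on $\operatorname{Gal}(L_n/K(\mu_{p^n}))$ as multiplication by $1-e$. Hence $t_n$ fixes $K_SL_n$. Also $\chi_w(t)=e$, and the other characters of $Q$ vanish on $t$. So $t$ acts as $\alpha$ on $W$ and as $\alpha^{-1}$ on $W^*$.

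Let $N\subset\mathcal G$ be the normal subgroup of those $\sigma$ such that every $\sigma_n$ fixes $K_SL_n$ and all characters of $Q$ vanish on $\sigma$. It acts trivially on $W$, $W^*$ and $k(1)$. It contains $[t,g]=tgt^{-1}g^{-1}$ for every $g\in\mathcal G$.

Fix $\sigma\in Nt$ and finitely many global 1-cochains. Choose finite Galois extensions $F_n\supseteq L_n$ through which the $n$-th representatives of these cochains and all the $\chi_{w',n}$ factor. Require $F_n$ to contain the $n$-th term of an exhaustion of $K_S$. By Chebotarev's theorem, choose $q_n\in\mathcal P$ with Frobenius $\sigma_n$ on $F_n$, avoiding the prescribed residue characteristics.

The prime $q_n$ splits completely in $L_n$, and $\operatorname{Pic}\mathcal O_{K,\Sigma_n}=0$. So class field theory gives a $\mathbf Z/p^n$-extension that is totally ramified at $q_n$, unramified elsewhere, and split at $\Sigma_n$. We obtain a scalar $q$ such that the given cochains take the same values at $\mathrm{Fr}_q$ and at $\sigma$.

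**Step 4: spanning.** Suppose that the $\beta_q$ do not span. Then there are $m\geq 1$, linearly independent $x_1,\dots,x_m\in X$, and linearly independent $\lambda_1,\dots,\lambda_m\in Y^\vee$, such that $\sum_i\lambda_i(\beta_qx_i)=0$ for all $q$.

Choose cocycles $x_i,b_i$ vanishing at $t$, which is possible because $\alpha\ne1$. Choose $\phi_i$ with $d\phi_i=x_i\cup b_i$. Put $x=(x_i)$, $b=(b_i)$ and $\phi=\sum\phi_i$, and pair $W^m$ with $(W^*)^m$ diagonally. By (4.1) and Step 3, the resulting function $\Phi$ vanishes on $Nt$.

For $\nu,\nu'\in N$ put $B(\nu,\nu')=\langle x(\nu),b(\nu')\rangle$. This is biadditive. The equation $d\phi=x\cup b$ gives
$$\phi(\nu t)=\phi(\nu)+\phi(t),\qquad\phi(\nu\nu')=\phi(\nu)+\phi(\nu')-B(\nu,\nu').$$
The vanishing of $\Phi$ gives $\phi(t)=0$ and $\phi(\nu)=B(\nu,\nu)/(\alpha-1)$. Substituting, we get
$$\alpha B(\nu,\nu')+B(\nu',\nu)=0 .$$
Interchanging $\nu$ and $\nu'$, and using $\alpha^2\ne1$, gives $B=0$. Now
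$$x([t,g])=(\alpha-1)x(g),\qquad b([t,g])=(\alpha^{-1}-1)b(g).$$
Hence $\langle x(g),b(g')\rangle=0$ for all $g,g'\in\mathcal G$.

The values of $x$ span a $\mathcal G$-submodule of $W^m$. By absolute irreducibility, a proper submodule is killed by a nonzero map $(w_i)\mapsto\sum a_iw_i$ with $a_i\in k$. That would contradict the independence of the $x_i$. So the values of $x$ span $W^m$. Likewise, the values of $b$ span $(W^*)^m$. These spaces are not orthogonal, a contradiction. ∎

**Proposition 4.2.** *Let $T\langle u\rangle$ be defined over $A$. Let $A\to\mathfrak o$ be a local homomorphism with kernel $\mathfrak P$, giving a simple, absolutely irreducible point with $u_w^{2e}\ne1$. There is a finite set $Q'$ of scalar ultraprimes with the following properties. Form $\tilde C_{Q\cup Q'}$ over $A[[s_q:q\in Q']]$, with $u_q=1+s_q$.*

1. *If $r\ge0$, its base change to $k[[s_q:q\in Q']]$ has torsion $H^2$.*
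2. *If $r=1$, then $\theta$ is surjective for its base change to $B'=A_{\mathfrak P}[[s_q:q\in Q']]$.*

*Proof.* Put $h_i=\dim\tilde H^i(W)$, so that $h_1-h_2=r$. Choose $Q'$ whose Bocksteins form a basis of $\operatorname{Hom}(\tilde H^1(W),\tilde H^2(W))$. A minimal model over $B'$ has the form
$$B'^{\,h_1}\xrightarrow{D_0+\Xi}B'^{\,h_2},$$
where $D_0$ is constant and $\Xi$ has no constant term. The coefficient of $s_q$ in $\Xi$ specializes to $\beta_q$. By the formal inverse function theorem, the entries of $\Xi$ are a system of power series variables for $B'$ over $A_{\mathfrak P}$.

So $D_0+\Xi$ is a flat base change of the generic $h_2\times h_1$ matrix over $A_{\mathfrak P}$. This proves (1). If $r=1$ and $h_2>0$, the maximal minors of the generic matrix generate an ideal of grade two. Its kernel is therefore generated by the vector of signed maximal minors [Ei, Theorem 20.9]. The case $h_2=0$ is trivial. This proves (2). ∎

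## 5. Proof of Theorem 2.1

The associated primes of $R_Q$ are the $\mathfrak pR_Q$ with $\mathfrak p\in\operatorname{Ass}R$. In particular, a power series is a nonzerodivisor if it is nonzero modulo $\mathfrak m_R$, or if its constant term is a nonzerodivisor.

**Step 1: two preliminary twists.** For $v\in S$, let $\pi_v$ generate a positive power $v^h$. Let $\kappa_v:G_\Omega\to\mathbf Z_p(1)$ be its Kummer character. Since $\pi_v$ is independent of the units, $\kappa_v\ne0$, so its kernel is nowhere dense. Condition (H3) is open in $\gamma$. We may therefore assume that $\kappa_v(\gamma)\ne0$ for every $v\in S$.

Choose an exhaustion of $\overline K$ by finite Galois extensions, whose $n$-th term contains $\Omega_n$ and all the $\pi_v^{1/p^n}$. Choose two primes with Frobenius $\gamma$ on the $n$-th term. By §2, these give ultraprimes $q_1,q_2$ with $\lim\mathrm{Fr}_{q_i}=\gamma$. Put $Q_0=\{q_1,q_2\}$ and $u_i=u_{q_i}$.

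By Artin reciprocity, $h\chi_{q_1,n}(\mathrm{Fr}_v)$ has the same order as $\kappa_v(\gamma)$ modulo $p^n$. Hence $\chi_{q_1}(\mathrm{Fr}_v)\ne0$. Modulo $\mathfrak m_R$, the series $u_1^{\chi_{q_1}(\mathrm{Fr}_v)}$ is therefore transcendental over the residue field. Setting the other variables to zero shows that
$$E_v\notin\mathfrak m_RR_Q\qquad(v\in S,\ Q\supseteq Q_0).\tag{5.1}$$

We shall enlarge $Q$ only by batches of ultraprimes that are scalar for $(Q,q_1)$ or $(Q,q_2)$. For every resulting $Q$ and every $w\in Q$, the element
$$P_w=\det(1-\mathrm{Fr}_w\mid T_{Q\smallsetminus w})$$
is a nonzerodivisor. Indeed, setting variables to zero turns it into $\det(1-\gamma\mid T)$ or $(1-u_i^e)^d$. Consequently, no prime of $R_Q$ of depth at most one contains any of the pairs
$$(u_1^{2e}-1,\ u_2^{2e}-1),\qquad(s_w,\ P_w)\quad(w\in Q).\tag{5.2}$$

**Step 2: removing finitely many divisors.** Let $\mathcal Z\subset\operatorname{Spec}R$ be the locus where (H1) or (H2) fails. It is closed, by Burnside's theorem and semicontinuity of rank. It contains no associated prime, so it lies in the zero locus of a nonzerodivisor. Thus it has only finitely many primes of depth one. Let $\mathcal F$ consist of those among them that do not contain $a$, together with $\operatorname{Ass}R$.

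We claim that $Q$ can be chosen so that, for every $\mathfrak p\in\mathcal F$,
$$\tilde C_Q(T_Q)_{\mathfrak pR_Q}\text{ is a free module of rank one placed in degree }1.\tag{5.3}$$
Once (5.3) holds for $\mathfrak p$, it survives further enlargements. This follows from Lemma 3.1(2) and semicontinuity, since $1-u_i^e\notin\mathfrak pR_Q$. So it suffices to treat one $\mathfrak p$.

By (5.1), there is a point of $R_Q/\mathfrak pR_Q$ at which
$$(u_1^{2e}-1)\prod_{v\in S}E_v\prod_{w\in Q}s_w\ne0 .$$
It is simple by Lemma 3.2. If $T\otimes\kappa(\mathfrak p)$ is absolutely irreducible, choose the point in the open locus of absolute irreducibility. Proposition 4.2(1) then gives $Q'$ for which $\tilde H^2$ is torsion over $k[[s_q:q\in Q']]$.

Otherwise, every $v\mid p$ is relaxed, since $a\notin\mathfrak p$. After enlarging $k$, filter $T\otimes\mathfrak o$ so that the graded pieces $T_i$ are free and the $T_i\otimes k$ are absolutely irreducible. Give each $T_i$ the relaxed condition at every $v\in S$. The resulting points are simple, and $r(T_i)=d^-(T_i)\ge0$. Apply Proposition 4.2(1) to each of them, with disjoint batches, and let $Q'$ be the union.

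Over $k[[s_q:q\in Q']]$, every graded piece now has torsion global $H^2$; to see this, set the variables of the other batches to zero. The same then holds for $T$. The map $\tilde C\to C$ is a quasi-isomorphism over this ring, because its cone is perfect and is acyclic at the closed point by Lemma 3.2. So again $\tilde H^2$ is torsion.

In both cases, the fibre of the complex at $\ker(R_{Q\cup Q'}\to k[[s_q:q\in Q']])$ is concentrated in degree one. This prime contains $\mathfrak pR_{Q\cup Q'}$, which proves (5.3). Fix such a $Q$.

**Step 3: there are no poles.** Write $\Delta=\Delta(\tilde C_Q(T_Q))$. By (5.3), $\theta$ is an isomorphism over the total ring of fractions of $R_Q$. Put $\mathfrak z_Q=\theta^{-1}(c_Q)$.

A fraction over a Noetherian ring is integral if it is integral at every prime of depth at most one. So, to prove that $\mathfrak z_Q\in\Delta[1/a]$, it suffices to show that
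$$c_Q\in\theta(\Delta_{\mathfrak P})\tag{5.4}$$
for every prime $\mathfrak P\not\ni a$ of depth at most one. Let $\mathfrak p=\mathfrak P\cap R$.

Suppose that $\mathfrak p\in\mathcal Z$. By flatness,
$$\operatorname{depth}(R_Q)_{\mathfrak P}=\operatorname{depth}R_{\mathfrak p}+\operatorname{depth}(R_Q/\mathfrak pR_Q)_{\mathfrak P}.$$
The first summand is positive, and the ring in the second is a domain. Hence $\mathfrak p\in\mathcal F$ and $\mathfrak P=\mathfrak pR_Q$. So (5.4) follows from (5.3).

Suppose that $\mathfrak p\notin\mathcal Z$. Choose a point with kernel $\mathfrak P'\supseteq\mathfrak P$, lying over the complement of $\mathcal Z$, at which one member of each pair (5.2) is nonzero. It is absolutely irreducible and simple, and $u_i^{2e}\ne1$ for some $i$.

Apply Proposition 4.2(2) with $w=q_i$. Over $(R_Q)_{\mathfrak P'}[[s_q:q\in Q']]$, the class $c_{Q\cup Q'}$ lies in the image of $\theta$. Set the new variables to zero. The Euler factors $(1-u_i^e)^d$ are units at $\mathfrak P'$, so Lemma 3.1 gives $c_Q\in\theta(\Delta_{\mathfrak P'})$. Localizing gives (5.4).

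Thus $\mathfrak z_Q\in\Delta[1/a]$. Wherever the amplitude is $[1,2]$, the module $\tilde H^1$ embeds locally in a free module. So the equality $\theta(\mathfrak z_Q)=c_Q$, known at the associated primes, holds at every such prime of $R_Q[1/a]$.

**Step 4: descent.** Set the variables outside $Q_0$ to zero. By Lemma 3.1(2), $\mathfrak z_Q$ gives an element $\mathfrak z_{Q_0}\in\Delta(\tilde C_{Q_0}(T_{Q_0}))[1/a]$. Take a prime of $R_{Q_0}[1/a]$ where this complex has amplitude $[1,2]$. Then $\tilde C_Q(T_Q)$ has the same amplitude at its preimage. By (2.2) and Lemma 3.1(3),
$$P\cdot\inf\big(\theta(\mathfrak z_{Q_0})-c_{Q_0}\big)=0,$$
where $P$ is a power of $1-u_1^e$. Inflation is injective on $H^1$, this $H^1$ is torsion-free, and $P$ is a nonzerodivisor. So $\theta(\mathfrak z_{Q_0})=c_{Q_0}$.

Repeat this argument from $Q_0$ to $\emptyset$, with $P=\det(1-\gamma\mid T)^2$. This proves Theorem 2.1. ∎

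## 6. Proofs of Theorems A and B

### Proof of Theorem A

Give $\mathbf T$ the relaxed condition at $v\mid p$, and type (U) with $T^{I_v}\otimes\Lambda$ at the other $v\in S$. For $v\nmid p$, Frobenius has infinite order in $\Gamma$. So $\mathrm{Fr}_v-1$ is injective on $H^1(I_v,T)\otimes\Lambda$, and
$$\operatorname{Cone}(U_v\to C_v)\simeq H^2(G_v,\mathbf T)[-2].$$
Hence $C=\tilde C_S(\mathbf T)$ has $H^i(C)=\mathbf H^i$ for $i=1,2$. Duality and the relaxed condition at $p$ give $H^3(C)=0$.

The same description applies to each $\mathbf T_{\mathfrak n}$. Classes that are norm-compatible in the cyclotomic tower are unramified away from $p$ [Ru, Appendix B.3]. So $c$ gives an Euler system for $\mathbf T$ in the sense of §2, with $c_\emptyset=c_\infty$.

Condition (H3) may fail, so we first twist. For $m\ge1$, choose $q\in\mathcal P$ split completely in $\Omega_m$. Choose a cyclic quotient $G$ of $\operatorname{Gal}(K(q)/K)$ of order $p^m$, totally ramified at $q$. Let $N_G$ be the norm element and put $R'=\Lambda[G]/(N_G)$. Remove from $\mathcal P$ the primes with the residue characteristic of $q$. The classes $c_{\mathfrak n\cup q}$ give an Euler system for the twist $\mathbf T\otimes R'$, with the relaxed condition at $q$.

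The associated primes of $R'$ come from the nontrivial characters of $G$. We check the three hypotheses.

- (H1) holds because the fibres are twists of $V$.
- (H2) holds at $q$, where inertia acts by a nontrivial scalar character. At $v\mid p$, an inertia element with nontrivial image in $\Gamma$ has eigenvalues transcendental over $\mathbf Q_p$. At the other places, (H2) holds by construction.
- (H3) holds for any $\gamma\in I_q$ generating $G$, because $1-[\gamma]^{-1}$ divides $p^m$ in $R'$.

Theorem 2.1, with $a=1$, gives an element of the determinant over $R'$. Lift it to an element $\mathfrak z_G$ over $\Lambda[G]$. Let $\mathfrak z_m\in\Delta(C)$ be its image under augmentation and (2.1).

Put $A=\Lambda_{(\varpi)}$. The complex $C_A$ has amplitude $[1,2]$, by the same transcendence argument over the residue field. For the same reason, the Euler factor at $q$ is a unit in $A$. So the Selmer complex over the local ring $A[G]$ has a model $[A[G]^{h+1}\to A[G]^h]$.

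In this model, $\theta(\mathfrak z_G)-c_{\{q\}}$ is divisible by $N_G$. Apply augmentation and cancel the Euler factor. Since $H^1(C_A)$ is saturated in $A^{h+1}$, we get
$$\theta(\mathfrak z_m)\equiv c_\infty\pmod{p^mH^1(C_A)}.$$

Write $\mathfrak z_m=f_m\mathfrak e$ for a basis $\mathfrak e$ of $\Delta(C)$. Choose a basis of $H^1(C_A)$ in which $\theta(\mathfrak e)$ and $c_\infty$ have coordinates in $\Lambda$. As $p^mA\cap\Lambda=p^m\Lambda$, the congruences hold in $\Lambda$. A limit point $f\in\Lambda$ of the $f_m$ satisfies $\theta(f\mathfrak e)=c_\infty$ in $H^1(C_A)$. Apply Lemma 2.2 at every height-one prime of $\Lambda$. ∎

### Proof of Theorem B

Suppose that $Y(V)\ne0$. Put $h_i=\dim\tilde H^i(V)$. As in Step 1 of §5, choose a set $Q$ of $m>h_1h_2$ ultraprimes with limiting Frobenius $\gamma$. Let $\mathfrak a=(s_q:q\in Q)\subset R_Q$, where $R=\mathcal O$.

At $\mathfrak a$, a minimal model of $\tilde C_Q(T_Q)$ is given by an $h_2\times h_1$ matrix. By Krull's height theorem, some prime $\mathfrak P\subsetneq\mathfrak a$ contains all its entries. Some $s_w$ is not in $\mathfrak P$. Since $(u_w^{2e}-1)/s_w\notin\mathfrak a$, we also have $u_w^{2e}-1\notin\mathfrak P$.

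There is an open neighbourhood of $\mathfrak a$ on whose fibres the following hold:

- $p\ne0$;
- each $\dim H^2(U_v)$, for $v\in S\cup Q$, is at most its value at $\mathfrak a$;
- $c_Q$ is nonzero in global $H^1$.

For the last condition, note that the global complex has amplitude $[1,2]$ near $\mathfrak a$, and that $c_Q$ specializes there to $\det(1-\gamma\mid V)^mc_\emptyset\ne0$.

Choose a point $W$ in this neighbourhood, with kernel containing $\mathfrak P$ and with $u_w^{2e}\ne1$. It is absolutely irreducible, and $\dim\tilde H^2(W)\ge h_2$. At $\mathfrak a$, the group $H^3_c$ and the local $H^2$ at $Q$ vanish. So (3.1) gives $\dim Y(W)\ge\dim Y(V)>0$.

By Proposition 4.1, some scalar $q$ has $\beta_q(c_Q)\ne0$. But $c_{Q\cup q}$ lifts $(1-\alpha)^dc_Q$ to $W[\epsilon]$, so $\beta_q(c_Q)=0$. This is a contradiction. ∎

## 7. Applications

### Kato's divisibility

Let $f$ be a newform of weight at least two, and let $\lambda$ be a prime of its coefficient field above an odd $p$. We use the notation of [Ka2, §12], with $T=V_{O_\lambda}(f)$.

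**Corollary 7.1.** *For every height-one prime $\mathfrak p$ of $O_\lambda[[\operatorname{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q)]]$, including those containing $p$,*
$$\ell\big(\mathbf H^2(T)_{\mathfrak p}\big)\le\ell\big(\mathbf H^1(T)_{\mathfrak p}/Z(f,T)_{\mathfrak p}\big).$$

*Proof.* By [Ka2, Theorems 12.4 and 12.5(2)], $Z(f,T)_{\mathfrak p}$ is free of rank one. By [Ka2, Theorem 12.6 and Example 13.3], $Z(f,T)$ has a submodule of finite index generated by the Iwasawa classes of Euler systems for $T$. One of these classes generates $Z(f,T)_{\mathfrak p}$. The representation attached to $f$ is odd, and it is absolutely irreducible by Ribet's theorem. Apply Theorem A to the Teichmüller twist corresponding to $\mathfrak p$. ∎

### Rankin–Selberg convolutions

Let $f,g$ be newforms of weights $k>l\ge1$. We keep the running assumptions of [KLZ, §11]: $p\ge5$, $p\nmid N_fN_g$, and both forms are ordinary, non-Eisenstein and $p$-distinguished. Let $V=(V_f\otimes V_g)^\vee$, where $V_f,V_g$ are the cohomological representations. Let $L(f,g,s)$ and $L_p(f,g)$ be the complex and $p$-adic $L$-functions of [KLZ].

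The ordinary filtrations give $G_{\mathbf Q_p}$-subspaces of dimensions two and three,
$$V^{f}=\mathscr F^+V_f^\vee\otimes V_g^\vee\ \subset\ V^+=V^f+V_f^\vee\otimes\mathscr F^+V_g^\vee .$$
The four products of Hecke parameters at $p$ have valuations $0$, $l-1$, $k-1$, $k+l-2$, and complex absolute value $p^{(k+l-2)/2}$. So none of them is a power of $p$, and there are no exceptional zeros.

We use the following results from [KLZ, §§2.7, 8, 10.2 and 11.4], on each component $\Lambda$ of the Iwasawa algebra of $\mathbf Q(\mu_{p^\infty})$. Fix $c>1$ prime to $6pN_fN_g$.

- The Beilinson–Flach classes give an Euler system over $\Lambda$ satisfying the local condition $V^+$ at $p$.
- The local Iwasawa cohomology of $V^+/V^f$ is concentrated in degree one, where the Coleman map identifies it with $\Lambda[1/p]$.
- The bottom class maps to $e_cL_p(f,g)$, up to a unit, where $e_c(s)=1-c^{2s-k-l}(\varepsilon_f\varepsilon_g)(c)^{-1}$.
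- For integers $l\le s\le k-1$, the value $L_p(f,g,s)$ is a nonzero multiple of $L(f,g,s)$.

Write $\tilde H^i_f$ and $\tilde H^i_+$ for Selmer cohomology over $\Lambda[1/p]$, with the conditions $V^f$ and $V^+$ at $p$, and unramified conditions elsewhere.

**Corollary 7.2.** *Suppose that $V$ is absolutely irreducible.*

1. *On each component where $L_p(f,g)\ne0$, the module $\tilde H^2_f$ is torsion, and its characteristic ideal divides $e_cL_p(f,g)$ in $\Lambda[1/p]$.*
2. *Let $s$ be an integer with $l\le s\le k-1$ and $L(f,g,s)\ne0$. If $\varepsilon_f\varepsilon_g=1$ and $2s=k+l$, assume also that $N_f$ and $N_g$ are coprime. Then*
$$H^1_{\mathrm f}(\mathbf Q,V(1-s))=H^1_{\mathrm f}(\mathbf Q,V^\vee(s))=0 .$$

*Proof.* The condition $V^+$ has $r=1$. Hypotheses (H1) and (H2) hold as in §6.

For (H3), let $H=G_{\mathbf Q(\mu_{N_fN_gp^\infty})}$. Both $V_f$ and $V_g$ have determinant one on $H$. So for $\gamma\in H$,
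$$\det(1-\gamma\mid V)=\big(\operatorname{tr}(\gamma\mid V_f)-\operatorname{tr}(\gamma\mid V_g)\big)^2 .$$
If this vanished identically, the two semisimple restrictions to $H$ would be isomorphic. They are self-dual, so $V^H\ne0$. Then $G_{\mathbf Q}$ would act on $V$ through an abelian group, contrary to absolute irreducibility.

Apply Theorem 2.1 with $a=p$. By irreducibility, the complexes have amplitude $[1,2]$ over $\Lambda[1/p]$. Lemma 2.2 shows that $\operatorname{char}\tilde H^2_+$ divides $\operatorname{char}(\tilde H^1_+/c_\emptyset)$. Part (1) follows from the exact sequence
$$0\to\tilde H^1_+\to\Lambda[1/p]\to\tilde H^2_f\to\tilde H^2_+\to0 .$$

For (2), suppose first that $e_c(s)\ne0$ for some $c$. By (1), the Selmer complex of $V(1-s)$ with condition $V^f$ has $H^2=0$. Its Euler characteristic is zero, so it is acyclic. The subspace $V^f$ is the Panchishkin subspace for this twist, and there are no exceptional zeros. So the complex computes the two Bloch–Kato groups.

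In the remaining case, the levels are coprime and both characters are trivial. Then $L(f,g,s)$ is the primitive $L$-function, and its functional equation gives $L(f,g,s-1)\ne0$. Apply the case already proved to $s-1$. This interchanges the two Selmer groups. ∎

The case $k=2$, $l=1$ answers the question at the end of the introduction of [St].

### $\mathrm{GSp}_4$ over an imaginary quadratic field

Let $K$, $\Pi$, $\psi$, $p$ and $c$ be as in [Gr]. Thus $K$ is imaginary quadratic, $\Pi$ is a general-type cuspidal representation of $\mathrm{GSp}_4/\mathbf Q$ of weight $k_1\ge k_2\ge3$, and $\psi$ has infinity type $(-1,0)$. Put
$$V=V_\Pi^\vee(2-k_2)\otimes\psi_{\mathfrak P}^{-1}.$$
The first main theorem of [Gr] constructs classes for $V$ over the $p$-parts of ray class fields. They come from a fixed lattice $T$ and satisfy the Euler system relations at split primes. Let ${}_c\mathbf z^{\Pi,\psi}\in H^1(K,V)$ be the bottom class.

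**Corollary 7.3.** *Suppose that $k_1>k_2$, that $V_\Pi|_{G_K}$ is absolutely irreducible, and that ${}_c\mathbf z^{\Pi,\psi}\ne0$. Then the Selmer group of $\operatorname{Hom}(T,\mu_{p^\infty})$ that is strict at the places dividing $pN_\Pi$ is finite.*

For level one, this is the finiteness statement of [Gr], with its hypotheses (H2) and (H3) replaced by irreducibility in characteristic zero.

*Proof.* Let $S$ contain the places dividing $cp$, the level, the norm of the modulus of $\psi$, and the discriminant of $K$. Use relaxed conditions, and let $\mathcal P$ consist of the split primes outside $S$.

Irreducibility makes $H^0(K^{\rm ab},V/T)$ finite. So, after multiplication by a fixed power of $p$, the norm relations hold with coefficients in $T$.

At $v\nmid pN_\Pi$, the representation $V$ is potentially unramified and pure of weight $k_2-k_1-2\notin\{0,-2\}$. Hence its local cohomology and that of $V^*$ vanish over every finite extension of $K_v$. For $v\notin S$, it follows that every local class with coefficients in $T$ is unramified. So we have an Euler system in the sense of §2.

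It remains to find $\gamma$. The field $\Omega$ is finite over $K(\mu_{p^\infty})$. On $G_\Omega$, the character $\det V_\Pi$ has finite order, while $\psi_{\mathfrak P}$ has infinite order. So the trace is nonzero on the Lie algebra $\mathfrak h\subset\operatorname{End}V$ of the image of $G_\Omega$.

The span of $\mathfrak h$ over the coefficient field is a $G_K$-submodule of the semisimple module $\operatorname{End}V$. It has a nonzero invariant functional, hence a nonzero invariant vector. By Schur's lemma it contains the identity. So the determinant does not vanish identically on $\mathfrak h$. Take $\gamma\in G_\Omega$ acting as the exponential of a small invertible element of $\mathfrak h$.

By Theorem B, every class in $H^1(G_S,V^*)$ that is locally trivial on $S$ is zero. Local triviality is automatic at $v\nmid pN_\Pi$. The stated Selmer group therefore has corank zero. ∎
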